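\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\distr}{\mathcal{D}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathsf{d}}

\title[Sub-Riemannian balls of infinite topological type]{Sub-Riemannian balls of infinite topological type, with applications to small spheres and to the tameness of Carnot groups}
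\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a negative answer to a long-standing question of sub-Riemannian geometry: whether sufficiently small metric balls are homeomorphic to Euclidean balls. The failure occurs for polynomial vector fields, and at every scale. We construct a complete polynomial structure of constant rank on $\R^{318}$ whose balls $B(r)$ centered at the origin satisfy
\[
\operatorname{rank} H_3(B(r);\Z)=+\infty, \qquad \forall r>0 .
\]
The cycles come from two families of abnormal curves that meet only when some oscillators have completed an integer number of turns.

It follows that no sphere centered at the origin is a topological manifold, or has the homotopy type of a finite complex. We also deduce that the distance of a free Carnot group of large rank and step is not definable in any o-minimal structure. A smooth variant of the construction gives arbitrarily small non-contractible balls in dimension seven.
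\end{abstract}

\maketitle

\section{Introduction and results}

Let $(M,g)$ be a Riemannian manifold of dimension $n$, and let $B(r)$ and $S(r)$ be the open ball and the sphere of radius $r$ around a fixed point. By the Gauss lemma, for all sufficiently small $r$ there are homeomorphisms
\begin{equation}\label{eq:standard}
B(r)\simeq \R^n, \qquad S(r)\simeq \mathbb{S}^{n-1}.
\end{equation}
Small balls are thus the basic domains of local geometric analysis. For instance, Croke \cite{Croke} obtained universal volume bounds by applying to them the isoperimetric inequality that follows from Santal\'o's formula.

Prandi, Rizzi and Seri \cite{PRS} carried Santal\'o's formula, with its spectral and isoperimetric consequences, over to sub-Riemannian geometry. Their domains are compact submanifolds with boundary, and they illustrate their bounds on metric balls of Carnot groups. On a general sub-Riemannian manifold, however, it has not been known whether a small ball is a manifold with boundary even in the topological sense. The Riemannian argument breaks down, since the cut locus accumulates at the center. In a Carnot group, dilations give \eqref{eq:standard} at once. A general structure is a perturbation of a dilation-invariant one, but its distance need not be Lipschitz near the endpoints of abnormal minimizers, and so the perturbation might change the topology of the level sets.

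The validity of \eqref{eq:standard} is one of the open problems collected in Montgomery's book \cite[Ch.~10]{MontgomeryBook}; see also Gromov's discussion of small balls in \cite{Gromov}. For results on small balls and spheres under additional hypotheses we refer to Baryshnikov \cite{Baryshnikov}, Rifford \cite{Rifford}, and the recent work of Rizzi and Rovelli \cite{RR}. We are not aware of any earlier counterexample, even in the $C^\infty$ category. Here we show that \eqref{eq:standard} can fail for all radii at once, for an explicit polynomial structure.

\subsection{Setting}
A sub-Riemannian structure on $\R^n$ is a smooth bracket-generating distribution $\distr$ of constant rank, with a smooth scalar product. We call it \emph{polynomial} if it has a global orthonormal frame of vector fields with polynomial coefficients. Its distance $\dd$ induces the Euclidean topology. We denote the origin by $o$, and we set
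\[
B(r)=\{\dd(o,\cdot)<r\},\qquad \bar B(r)=\{\dd(o,\cdot)\le r\},\qquad S(r)=\{\dd(o,\cdot)=r\}.
\]
Homology is singular homology with integer coefficients.

\subsection{Topology of balls and spheres}

\begin{theorem}[Balls of infinite type]\label{t:main}
There is a complete polynomial sub-Riemannian structure of rank $17$ on $\R^{318}$ with the following property. For every $r>0$ there are infinitely many continuous maps $\mathbb{S}^3\to B(r)$ whose classes are linearly independent in $H_3(\bar B(r))$. In particular, both $H_3(B(r))$ and $H_3(\bar B(r))$ have infinite rank.
\end{theorem}

Thus no ball centered at $o$, open or closed, is contractible, and no such closed ball is a topological manifold with boundary. The spheres are just as far from the Riemannian ones.

\begin{cor}[Spheres]\label{c:spheres}
For the structure of Theorem~\ref{t:main} and every $r>0$, the \v{C}ech cohomology group $\check H^{314}(S(r))$ has infinite rank. Hence $S(r)$ is not a topological manifold, and it is not homotopy equivalent to a finite complex.
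\end{cor}

The dimension in Theorem~\ref{t:main} has not been optimized. Most of the coordinates serve to produce oscillations out of polynomials. With flat functions a much smaller example is available, although only for a sequence of intervals of radii.

\begin{prop}[A smooth example in low dimension]\label{p:smooth}
There are a complete smooth sub-Riemannian structure of rank $5$ on $\R^7$, and non-empty open intervals $I_j\subset(0,+\infty)$ with $\sup I_j\to 0$, such that $H_3(B(r))\neq 0$ and $H_3(\bar B(r))\neq 0$ for all $r\in I_j$. For these radii, $S(r)$ is not homeomorphic to $\mathbb{S}^6$.
\end{prop}

\begin{rmk}
In both examples the orthonormal frame is divergence-free, and it projects onto the coordinate frame of a Euclidean space. Taking the fibers of this projection as vertical bundle and the Lebesgue measure as volume, the hypotheses (\textbf{H1}) and (\textbf{H2}) of \cite{PRS} hold, and the reduced geodesics are the lifts of straight lines. So the reduced geodesic flow can be as simple as in a Carnot group while \eqref{eq:standard} fails.
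\end{rmk}

\subsection{Tameness in Carnot groups}

In the absence of abnormal minimizers, small spheres of analytic structures are subanalytic; see \cite{AG} and the references therein. This is false for the Martinet structure \cite{ABCK}, which led to the study of spheres in larger tame classes, such as the exp-log one \cite{BT}. Theorem~\ref{t:main} shows that no o-minimal class is large enough. This remains true for Carnot groups, although their balls satisfy \eqref{eq:standard}. Let $\F_{k,s}$ be the free Carnot group of rank $k$ and step $s$, in exponential coordinates.

\begin{cor}[Non-tameness]\label{c:carnot}
There is $s_0$ such that, for all $k\ge 17$ and $s\ge s_0$:
\begin{itemize}
\item[(i)] the unit ball of $\F_{k,s}$, and hence its distance, is not definable in any o-minimal expansion of the real field;
\item[(ii)] there is a closed contractible subgroup $H\subset \F_{k,s}$ such that, for every $r>0$, the third homology group of the tube $\{g\mid \dd(g,H)<r\}$ has infinite rank.
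\end{itemize}
\end{cor}

\subsection{Remark on the mechanism}

A vertical coordinate $\tau$, the \emph{clock}, is advanced by running a loop in one of two horizontal planes. Sharing the work between the two planes is expensive. A nearly minimizing curve must therefore choose one of two \emph{routes}, and along it the clock is nearly monotone.

Further coordinates record a function $w$ of the clock, together with many of its derivatives. The last coordinate $z$ accumulates the action
\[
\int |P(\tau,w,w')|^2\,d\tau+|G(\text{endpoint})|^2,
\]
with a plus sign on the first route and a minus sign on the second. Hence the two routes can reach the same point only if $w$ almost solves the boundary value problem $P=0$, $G=0$. We choose $P$ and $G$ so that this problem has many isolated solutions of small amplitude, whose final times approximate every positive number at a polynomial rate. Each of them gives an isolated meeting of the two routes just inside the sphere, and each such meeting creates a homology class.

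\subsection{Afterwords and further developments}

The use of a coordinate that integrates a square to confine competitors goes back to Montgomery's abnormal minimizer \cite{MontgomeryAbn} and to Liu and Sussmann \cite{LS}. Lemma~\ref{l:penalty} is a higher order relative of their estimates. The same device underlies the non-smooth and branching geodesics of \cite{CJM,RSS}. The idea of encoding polynomial differential equations in abnormal curves appears in the work of Hakavuori \cite{Hakavuori}.

Another problem of \cite[Ch.~10]{MontgomeryBook}, the Sard conjecture, was recently disproved in the smooth category by Lerario, Rizzi and Tiberio \cite{LRT}, and then for equiregular distributions by Wang and Zelenko \cite{WZ}. We do not use those constructions. Our examples are not equiregular at the center of the balls, and we leave the following unanswered.

\medskip
\textbf{Open question.} Does \eqref{eq:standard} hold for all equiregular structures, or at least for left-invariant structures on Lie groups?

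\subsection{Structure of the paper}

Section~\ref{s:srg} describes the class of structures that we use. Section~\ref{s:prelim} contains the estimates on the two routes, the topological criterion, and an inequality for nearly monotone clocks. Theorem~\ref{t:main} is proved in Section~\ref{s:main}, and Proposition~\ref{p:smooth} in Section~\ref{s:smooth}; the latter can be read right after Section~\ref{s:bridges}. The two corollaries are proved in Section~\ref{s:applications}.

\section{Sub-Riemannian geometry}\label{s:srg}

General references are \cite{ABB,MontgomeryBook}. Write the points of $\R^n$ as $(h,q_1,\dots,q_{n-k})$, with $h\in\R^k$. We call a structure \emph{triangular} if its distribution is defined by equations
\[
dq_j=\sum_{l=1}^k a_{jl}(h,q_1,\dots,q_{j-1})\,dh_l,\qquad j=1,\dots,n-k,
\]
with smooth coefficients, and its metric is $|dh|^2$. The horizontal lifts of the fields $\partial_{h_l}$ form a global orthonormal frame.

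All curves are parametrized on $[0,1]$. Any $h\in H^1([0,1],\R^k)$ with $h(0)=0$ has a unique horizontal lift starting at $o$, obtained by successive integrations. Its \emph{energy} is $\int_0^1|\dot h|^2dt$, and $\dd(o,q)^2$ is the infimum of the energies of the lifts ending at $q$. Induction on $j$ gives the following two facts. First, the lifts of energy at most $r^2$ stay in a bounded set. Second, if a sequence of curves $h$ converges weakly in $H^1$, then the lifts converge weakly and uniformly, and so the integrals of any smooth one-form along them converge.

Consequently, if the structure is bracket-generating, $\bar B(r)$ is compact and it is the set of endpoints of the lifts of energy at most $r^2$. In particular the structure is complete. We also recall that, on compact sets, $\dd(q,q')\le C|q-q'|^{\beta}$ for some $C,\beta>0$.

\section{Preliminary constructions}\label{s:prelim}

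Throughout the paper $m=45$, and $\alpha$ is the polynomial one-form on $\C=\R^2$ given by
\[
\alpha=|x|^{2m-2}\,\mathrm{Im}(\bar x\,dx).
\]
In polar coordinates $\alpha=|x|^{2m}d\vartheta$. It is rotation invariant and homogeneous of degree $2m$, and it vanishes along radial segments. On $\C^2\ni(x_1,x_2)$ we denote by $\alpha_i$ the copy of $\alpha$ in the variable $x_i$. For a curve in $\C^2$, we denote by $\ell_i$ the Euclidean length of its component $x_i$.

\subsection{The two routes}

Let $c\in(0,+\infty)$ be the supremum of $\int\alpha$ over the loops in $\C$ based at $0$ of length at most $1$.

\begin{lemma}[Planar estimates]\label{l:planar}
\leavevmode
\begin{itemize}
\item[(i)] Any absolutely continuous curve of length $\ell$ from $0$ to $\xi\in\C$ satisfies
\[
\int|\alpha|\le c\,(\ell+|\xi|)^{2m}.
\]
\item[(ii)] There is $\eta>0$ with the following property. If $r>0$, $0\le \tau\le cr^{2m}$ and $|\xi|\le\eta r$, there is a curve from $0$ to $\xi$ along which $\alpha\ge0$ and $\int\alpha=\tau$, and whose length satisfies
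\[
\ell^2+|\xi|^2\le r^2-\tfrac14 r|\xi| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Adding a radial segment, we may assume that $\xi=0$. On each component of $\{x\ne0\}$ write $x=|x|e^{\ii\vartheta}$, and replace $\vartheta$ by a primitive of $|\dot\vartheta|$. The new loop $\tilde x$ satisfies $|\tilde x(t)-\tilde x(s)|\le\int_s^t|\dot x|$ for $s<t$. Indeed the two speeds agree on each component, and if $x$ vanishes somewhere in $[s,t]$ then $|x(s)|+|x(t)|\le\int_s^t|\dot x|$. So $\tilde x$ has length at most $\ell$, and $\int_{\tilde x}\alpha=\int_x|\alpha|$. We conclude by homogeneity.

(ii) By Ascoli's theorem, $c$ is attained by a loop $x_*$. By homogeneity its length is $1$, and we parametrize it by arclength. By (i), $\alpha\ge0$ along $x_*$. For small $b\ge0$ we have $|x_*|\le b$ on $[1-b,1]$, so the integral of $\alpha$ over $x_*|_{[0,1-b]}$ is at least $c-b^{2m}$. Dilate this arc so that the integral is $c$ again. For small $b$ the dilation factor is at most $1+b/2$. The dilated arc has length at most $1-b/2$, and its endpoint has modulus at most $2b$. This modulus is continuous in $b$, and it does not vanish identically near $b=0$. Using rotations, we find $\eta_1>0$ such that every $\xi$ with $|\xi|\le\eta_1$ is reached by a curve with $\alpha\ge0$, $\int\alpha=c$, and length at most $1-|\xi|/4$.

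Let $\eta=\min\{\eta_1/2,1/10\}$, and write $\tau=c\ell_0^{2m}$ with $0\le \ell_0\le r$. If $\ell_0\ge r/2$, scaling gives a curve with $\ell\le r-|\xi|/4$, and
\[
\ell^2+|\xi|^2\le r^2-\tfrac12 r|\xi|+\tfrac{17}{16}|\xi|^2\le r^2-\tfrac14 r|\xi|.
\]
If $\ell_0<r/2$, we follow the loop $\ell_0x_*$ and then the radial segment to $\xi$. In this case $\ell^2+|\xi|^2\le 0.37\,r^2$, which suffices.
\end{proof}

\begin{lemma}[Concentration]\label{l:routes}
There are absolute constants $\delta_0,C>0$ with the following property. Let $r>0$, $T=cr^{2m}$ and $0<\delta\le\delta_0$. Let $\gamma^1,\gamma^2$ be curves in $\C^2$ from $0$ to the same point $(0,\xi)$. Assume that, along $\gamma^i$,
\[
\ell_1^2+\ell_2^2\le r^2,\qquad \int(\alpha_1+\alpha_2)\ge(1-\delta)T,\qquad \int\alpha_i\ge\int\alpha_{3-i}.
\]
Then, along $\gamma^i$,
\[
r^2-\ell_i^2\le C\sqrt\delta\,r^2,\qquad \int|\alpha_{3-i}|\le C\delta^{m/2}\,T,\qquad \int(\alpha_1+\alpha_2)_-\le C\sqrt\delta\,T,
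\]
where $(\cdot)_-$ denotes the negative part.
\end{lemma}

\begin{proof}
By scaling we take $r=1$ and $T=c$. We use the following elementary fact. If $s\in[0,1]$ and $(1-s)^m\ge1/3$, then $s\le 1/40$, and therefore
\begin{equation}\label{eq:elementary}
(1-s)^m+(4s)^m\le 1-s+16s^2\le 1-s/2 .
\end{equation}

Consider $\gamma^1$, and set $s=1-\ell_1^2$. Then $|\xi|\le\ell_2\le\sqrt s$. By Lemma~\ref{l:planar}(i),
\[
\int|\alpha_1|\le c(1-s)^m,\qquad \int|\alpha_2|\le c(4s)^m .
\]
Since $\int\alpha_1\ge c(1-\delta)/2\ge c/3$, we can apply \eqref{eq:elementary}, and we get $1-\delta\le1-s/2$. So $s\le2\delta$, and $|\xi|\le\sqrt{2\delta}$.

Now consider $\gamma^2$, and set $s=1-\ell_2^2$. By Lemma~\ref{l:planar}(i) and the bound on $|\xi|$,
\[
\int|\alpha_1|\le cs^m,\qquad \int|\alpha_2|\le c\big((1-s)^m+C\sqrt\delta\big).
\]
For small $\delta_0$, \eqref{eq:elementary} applies again, and it gives $1-\delta\le1-s/2+C\sqrt\delta$.

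For both curves $s=O(\sqrt\delta)$, which proves the first two estimates. For both curves we have also shown that $\int(|\alpha_1|+|\alpha_2|)\le c(1+C\sqrt\delta)$. Together with $\int(\alpha_1+\alpha_2)\ge c(1-\delta)$, this proves the third one.
\end{proof}

\subsection{Bridges}\label{s:bridges}

Consider a bracket-generating triangular structure whose variables $h=(x_1,x_2,y)$ range in $\C^2\times\R^{k-4}$. Fix $r>0$. For $i=1,2$, let $C_i$ be the set of endpoints of the horizontal curves from $o$ of energy at most $r^2$ such that $\int\alpha_i\ge\int\alpha_{3-i}$. By Section~\ref{s:srg} these sets are compact, and $C_1\cup C_2=\bar B(r)$. The set of \emph{meeting points} is
\[
Z=C_1\cap C_2\cap\{x_1=0\}.
\]
It contains $o$. By the Cauchy--Schwarz inequality, any curve of energy at most $r^2$ has $\ell_1^2+\ell_2^2\le r^2$, as required in Lemma~\ref{l:routes}.

\begin{definition}
Let $K=[0,1]\times[-1,1]\times\Delta$, where $\Delta\subset\C$ is a closed disc centered at $0$. A \emph{bridge} to $q\in Z$ is a continuous map $f:\partial K\to\bar B(r)$ such that $x_1(f(t,\sigma,\xi))=\xi$ and
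\[
f(0,\sigma,0)=o,\qquad f(1,\sigma,0)=q,\qquad f(t,1,0)\in C_1,\qquad f(t,-1,0)\in C_2 .
\]
Since $\partial K\simeq\mathbb{S}^3$, a bridge defines a class in $H_3(\bar B(r))$.
\end{definition}

\begin{lemma}[Topological criterion]\label{l:bridge}
Let $\{Z_J\}$ be pairwise disjoint subsets of $Z\setminus\{o\}$, each of them open and closed in $Z$. Let $f_J$ be a bridge to a point of $Z_J$. Then the classes of the $f_J$ are linearly independent in $H_3(\bar B(r))$.
\end{lemma}

\begin{proof}
By Tietze's theorem there is a continuous function $\chi_J$ on $\bar B(r)$ equal to $1$ on $Z_J$ and to $-1$ on $Z\setminus Z_J$. Let $g=\dist(\cdot,C_2)-\dist(\cdot,C_1)$. Then $g\ge0$ on $C_1$, $g\le0$ on $C_2$, and the zero set of $g$ in $\bar B(r)$ is $C_1\cap C_2$. Hence we have a map
\[
\Phi_J=(\chi_J,g,x_1):\bar B(r)\to\R^4\setminus\{0\}.
\]
It is enough to show that $\Phi_J\circ f_I$ has degree $\pm1$ if $I=J$, and degree $0$ otherwise.

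Set $\Psi(t,\sigma,\xi)=(2t-1,\sigma,\xi)$ if $I=J$, and $\Psi(t,\sigma,\xi)=(-1,\sigma,\xi)$ otherwise. As a map $\partial K\to\R^4\setminus\{0\}$, it has the required degree. We claim that $(1-\lambda)\Phi_J\circ f_I+\lambda\Psi$ has no zeros on $\partial K$ for $0<\lambda\le1$. Its last component is $\xi$. So at a zero we have $\xi=0$, and then $t\in\{0,1\}$ or $\sigma=\pm1$. In the first case the first components of the two maps coincide, and they equal $\pm1$. In the second case the second component of the combination, multiplied by $\sigma$, is at least $\lambda$. This proves the claim.
\end{proof}

\subsection{Nearly monotone clocks}

The integral $\int|f|^2d\tau$ may be negative if $\tau$ is not monotone. When $f$ has many derivatives with respect to $\tau$, the loss is of high order.

\begin{lemma}[Coercivity]\label{l:penalty}
Let $N\ge2$ and $\epsilon>0$. Let $\tau:[0,1]\to\R$ be absolutely continuous, with $\int\dot\tau_-\le\epsilon$ and $\int|\dot\tau|\ge144N^2\epsilon$. Let $f_0,\dots,f_N$ be continuous vector-valued functions with $f_0(0)=0$ and $|f_N|\le A$. Assume that, for $j<N$, the function $f_j$ is absolutely continuous and $\dot f_j=f_{j+1}\dot\tau$. Then
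\[
\int|f_0|^2\,d\tau\ \ge\ \epsilon\sup|f_0|^2-C_NA^2\epsilon^{2N+1},
\]
where $C_N$ depends only on $N$.
\end{lemma}

\begin{proof}
Let $\rho=\sup|f_0|$ and $b=36N^2\epsilon$. We always have
\begin{equation}\label{eq:backward}
\int|f_0|^2d\tau\ge\int|f_0|^2|d\tau|-2\epsilon\rho^2 .
\end{equation}
If $\rho\le A(2b)^N$, the right hand side is at least $\epsilon\rho^2-3\epsilon A^2(2b)^{2N}$, and we are done. Assume then that $\rho>A(2b)^N$.

Fix $t\in[0,1]$. The total variation of $\tau$ is at least $4b$, so there is $t'$ such that the variation of $\tau$ between $t$ and $t'$ equals $2b$. Then $|\tau(t')-\tau(t)|\ge2b-2\epsilon\ge b$. For $s$ between $t$ and $t'$, repeated integration gives
\[
\Big|f_0(s)-\sum_{j<N}f_j(t)\frac{(\tau(s)-\tau(t))^j}{j!}\Big|\le A(2b)^N<\rho .
\]
Thus the polynomial $\sum_{j<N}f_j(t)X^j/j!$ is bounded by $2\rho$ on an interval of length $b$ with one endpoint at $0$. Markov's inequality yields $|f_1(t)|\le4N^2\rho/b$. Since $t$ is arbitrary and $f_0(0)=0$,
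\[
\rho^3\le3\int|f_0|^2|f_1||d\tau|\le\frac{\rho}{3\epsilon}\int|f_0|^2|d\tau| .
\]
By \eqref{eq:backward}, we conclude that $\int|f_0|^2d\tau\ge\epsilon\rho^2$.
\end{proof}

\section{The polynomial example}\label{s:main}

\subsection{A boundary value problem}

The unknown is a function
\[
w=(v,u_0,\dots,u_3,W_0,\dots,W_3)\in\R^5\times\C^4=\R^{13}
\]
of a real variable $\tau$. Let $P(\tau,w,w')$ be the polynomial map whose components are
\begin{gather}
\tau v'-24v,\qquad \tau u_l'-24u_l, \label{eq:euler}\\
v\,(\tau W_l'+25W_l)-482\pi\ii\,u_l\,(\tau^{241}W_l+v^9), \label{eq:oscillator}
\end{gather}
for $l=0,\dots,3$. For any real numbers $a,\omega_0,\dots,\omega_3$, the equation $P=0$ is solved by the entire functions
\begin{equation}\label{eq:solutions}
v=a\tau^{24},\qquad u_l=a\omega_l\tau^{24},\qquad W_l=a^9\tau^{-25}\big(e^{2\pi\ii\omega_l\tau^{241}}-1\big).
\end{equation}
Indeed, for any function $W(\tau)$ and any $a,\omega\in\R$, we have the identity
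\begin{multline}\label{eq:integral}
a\,e^{2\pi\ii\omega\tau^{241}}\frac{d}{d\tau}\Big[(\tau^{25}W+a^9)\,e^{-2\pi\ii\omega\tau^{241}}\Big]\\
=a\tau^{24}(\tau W'+25W)-482\pi\ii\,a\omega\tau^{24}\big(\tau^{241}W+(a\tau^{24})^9\big).
\end{multline}

The endpoint condition is $G=0$, where $G(\tau,w)=(W_0,\dots,W_3,G_4,G_5)$ and
\[
G_4=\tau^{699}u_0^3-v^2,\qquad
G_5=\tau^{483}u_0^3-\tau^{482}u_1u_0^2-\tau^{241}u_2u_0v-u_3v^2 .
\]
Notice that $P(\tau,0,0)=0$ and $G(\tau,0)=0$. Where $\tau$ and $v$ are positive, we define the \emph{amplitude} and the \emph{numbers of turns}
\[
\mathsf a=\frac{v}{\tau^{24}},\qquad n_l=\frac{\tau^{241}u_l}{v}.
\]
If also $n_0\ne0$, then
\begin{equation}\label{eq:G}
G_4=v^2\,(\mathsf a\,n_0^3-1),\qquad
G_5=\tau^{482}u_0^3\Big(\tau-\frac{n_1}{n_0}-\frac{n_2}{n_0^2}-\frac{n_3}{n_0^3}\Big).
\end{equation}
So, for the solutions \eqref{eq:solutions}, the condition $G=0$ says that the $n_l$ are integers, that the amplitude is $n_0^{-3}$, and that $n_1,n_2,n_3$ give an expansion of the final time in base $n_0$.

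\subsection{The structure}

We take coordinates
\[
x_1,x_2\in\C,\qquad \tau\in\R,\qquad w^{(0)},\dots,w^{(23)}\in\R^{13},\qquad z\in\R,
\]
for a total dimension of $4+1+24\cdot13+1=318$. We write $w=w^{(0)}$, $w'=w^{(1)}$ and $y=w^{(23)}$. Define
\[
D=\partial_\tau+\sum_{j=0}^{22}w^{(j+1)}\cdot\partial_{w^{(j)}},\qquad L=|P|^2+D(|G|^2).
\]
The distribution is given by the equations
\begin{equation}\label{eq:structure}
d\tau=\alpha_1+\alpha_2,\qquad dw^{(j)}=w^{(j+1)}d\tau\quad(0\le j\le22),\qquad dz=L\,(\alpha_1-\alpha_2),
\end{equation}
and the metric is $|dx_1|^2+|dx_2|^2+|dy|^2$. This structure is polynomial and triangular, and it has rank $17$. Along horizontal curves, $dF=DF\,d\tau$ for every smooth function $F$ of $\tau,w^{(0)},\dots,w^{(22)}$.

\begin{lemma}
The distribution \eqref{eq:structure} is bracket-generating.
\end{lemma}

\begin{proof}
Let $V_1=D+L\partial_z$ and $V_2=D-L\partial_z$. The orthonormal frame consists of the coordinate fields of $y$, and of the fields $\partial+\alpha_i(\partial)V_i$, where $\partial$ is a coordinate field of $x_i$. The bracket of the two fields associated with $x_i$ is $\pm2m|x_i|^{2m-2}V_i$. Taking $2m-2$ further brackets with one of them, we get a non-zero constant multiple of $V_i$. Hence the $C^\infty$-module generated by all iterated brackets, which is itself closed under brackets, contains $D$ and $L\partial_z$. Repeated brackets of $D$ with the fields $\partial_y$ give all the fields $\partial_{w^{(j)}}$, and so the module contains $\partial_\tau$ too. Finally, $L$ is a non-zero polynomial in $(\tau,w,w')$, so one of its partial derivatives is a non-zero constant. This gives $\partial_z$, and then the coordinate fields of $x_1,x_2$.
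\end{proof}

For the rest of the section we fix $r>0$, and we set $T=cr^{2m}$. The sets $C_1,C_2,Z$ are those of Section~\ref{s:bridges}. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, and the meaning of ``small'' and ``large'', depend only on $r$. Recall that all coordinates are $O(1)$ along curves of energy at most $r^2$.

\subsection{Meeting points}

\begin{prop}[Quantization]\label{p:quantization}
Let $\delta>0$ be small, and let $q\in Z$ satisfy $\tau(q)\ge(1-\delta)T$ and $v(q)>0$. Then, at $q$,
\[
|G|\lesssim\delta^{11},\qquad \mathsf a^{10}\,\big|e^{2\pi\ii n_l}-1\big|\lesssim\delta^{11},\quad l=0,\dots,3.
\]
\end{prop}

\begin{proof}
Let $\gamma^1,\gamma^2$ be curves from $o$ to $q$ as in the definition of $C_1,C_2$. By Lemma~\ref{l:routes} there is $\epsilon\asymp\sqrt\delta$ such that, along $\gamma^i$,
\[
\int\dot\tau_-\le\epsilon,\qquad \int|\alpha_{3-i}|\lesssim\epsilon^{45}.
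\]

\emph{Step 1: the action is small.} By \eqref{eq:structure},
\[
z(q)=\int_{\gamma^1}L\,d\tau-2\int_{\gamma^1}L\,\alpha_2=-\int_{\gamma^2}L\,d\tau+2\int_{\gamma^2}L\,\alpha_1 .
\]
Using the definition of $L$ and the fact that $G(o)=0$, we obtain
\[
\int_{\gamma^1}|P|^2d\tau+\int_{\gamma^2}|P|^2d\tau+2|G(q)|^2=O(\epsilon^{45}).
\]
We apply Lemma~\ref{l:penalty} to each curve, with $N=22$ and $f_j=D^jP$. Its hypotheses hold, because $D^jP$ does not depend on $y$ for $j\le21$, the map $D^{22}P$ is bounded along the curves, $P(o)=0$, and the variation of $\tau$ is at least $T/2$. It follows that
\begin{equation}\label{eq:small}
\sup_{\gamma^1}|P|\lesssim\epsilon^{22},\qquad |G(q)|\lesssim\epsilon^{22}.
\end{equation}
Since $\epsilon^{22}\asymp\delta^{11}$, the first estimate is proved. From now on we work along $\gamma^1$.

\emph{Step 2: the parameters are almost constant.} Let $\varphi$ be one of $v,u_0,\dots,u_3$, and let $\kappa=\varphi(q)/\tau(q)^{24}=O(1)$. We claim that
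\begin{equation}\label{eq:parameters}
\varphi(t)=\kappa\,\tau(t)^{24}+O(\epsilon^{22}),\qquad\forall t\in[0,1].
\end{equation}
If $\tau(t)<2\epsilon$, the variation of $\tau$ on $[0,t]$ is at most $4\epsilon$. Then $|\tau(t)|\le4\epsilon$, and integrating \eqref{eq:structure} twenty-three times we get $|\varphi(t)|\lesssim\epsilon^{23}$. This gives \eqref{eq:parameters}. If $\tau(t)\ge2\epsilon$, then $\tau\ge\tau(t)/2$ on $[t,1]$. On this interval $d(\tau^{-24}\varphi)=\tau^{-25}(\tau\varphi'-24\varphi)\,d\tau$. By \eqref{eq:euler} and \eqref{eq:small},
\[
\big|\kappa-\tau(t)^{-24}\varphi(t)\big|\lesssim\epsilon^{22}\int_t^1\tau^{-25}(\dot\tau+2\dot\tau_-)
\lesssim\epsilon^{22}\big(\tau(t)^{-24}+\epsilon\,\tau(t)^{-25}\big)\lesssim\epsilon^{22}\tau(t)^{-24},
\]
and \eqref{eq:parameters} follows again.

\emph{Step 3: the phases.} Define the constants $a=\mathsf a(q)$ and $\omega=u_l(q)/v(q)$. By \eqref{eq:parameters}, replacing $v$ by $a\tau^{24}$ and $u_l$ by $a\omega\tau^{24}$ changes the expression \eqref{eq:oscillator} by $O(\epsilon^{22})$. Hence, by \eqref{eq:small} and \eqref{eq:integral}, the function
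\[
F=(\tau^{25}W_l+a^9)\,e^{-2\pi\ii\omega\tau^{241}}
\]
satisfies $a|DF|\lesssim\epsilon^{22}$ along $\gamma^1$. The variation of $\tau$ is $O(1)$, and so $a|F(q)-F(o)|\lesssim\epsilon^{22}$. Now $F(o)=a^9$. Since $W_l$ is a component of $G$, we have $F(q)=a^9e^{-2\pi\ii n_l(q)}+O(\epsilon^{22})$. As $a=O(1)$, the second estimate follows.
\end{proof}

For a large integer $J$, write
\[
\lfloor TJ^3\rfloor-1=j_1J^2+j_2J+j_3,\qquad 0\le j_2,j_3<J,
\]
with integers $j_1,j_2,j_3$, and set $j_0=J$. All the $j_l$ are $O(J)$, and
\begin{equation}\label{eq:tauJ}
\tau_J:=\frac{j_1}{J}+\frac{j_2}{J^2}+\frac{j_3}{J^3}\qquad\text{satisfies}\qquad J^{-3}\le T-\tau_J\le2J^{-3}.
\end{equation}
Consider the closed set
\begin{equation}\label{eq:box}
U_J=\Big\{|\tau-\tau_J|\le J^{-3},\quad |J^3\mathsf a-1|\le\tfrac12,\quad |n_l-j_l|\le\tfrac13\ \text{ for } l=0,\dots,3\Big\}.
\end{equation}
These sets do not contain $o$. They are pairwise disjoint, by the condition on $n_0$.

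\begin{lemma}[Isolation]\label{l:isolation}
For large $J$, the set $Z_J=Z\cap U_J$ is open and closed in $Z$.
\end{lemma}

\begin{proof}
It suffices to show that all the inequalities in \eqref{eq:box} are strict at any $q\in Z_J$. By \eqref{eq:tauJ}, Proposition~\ref{p:quantization} applies with $\delta=3/(TJ^3)$, so that $\delta^{11}\asymp J^{-33}$. Since $\mathsf a^{10}\asymp J^{-30}$, we get $|e^{2\pi\ii n_l}-1|\lesssim J^{-3}$, and hence
\[
|n_l-j_l|\lesssim J^{-3}.
\]
On $U_J$ we have $v^2\asymp u_0^3\asymp J^{-6}$. By \eqref{eq:G} and the bound on $G$,
\[
|\mathsf a\,n_0^3-1|\lesssim J^{-27},\qquad \Big|\tau-\frac{n_1}{n_0}-\frac{n_2}{n_0^2}-\frac{n_3}{n_0^3}\Big|\lesssim J^{-27}.
\]
The partial derivatives of $n_1/n_0+n_2/n_0^2+n_3/n_0^3$ with respect to the $n_l$ are $O(J^{-1})$ in the range \eqref{eq:box}. Therefore $|\tau-\tau_J|\lesssim J^{-4}$ and $|J^3\mathsf a-1|\lesssim J^{-4}$.
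\end{proof}

\subsection{Construction of the cycles}

\begin{lemma}\label{l:cycles}
For large $J$ there is a bridge to a point of $Z_J$ whose image lies in the open ball $B(r)$.
\end{lemma}

\begin{proof}
Let $w_J$ be the solution \eqref{eq:solutions} with $a=J^{-3}$ and $\omega_l=j_l\tau_J^{-241}=O(J)$. We can write
\[
W_l=a^9\omega_l\,\tau^{216}E(\omega_l\tau^{241}),\qquad E(s)=\frac{e^{2\pi\ii s}-1}{s},
\]
where $E$ and all its derivatives are bounded on $\R$. Thus the derivatives of $W_l$ of order at most $24$ are $O(J^{-27+25})$ on $[0,T]$. Taking $v$ and the $u_l$ into account,
\begin{equation}\label{eq:wJ}
\|w_J\|_{C^{24}([0,T])}\lesssim J^{-2},\qquad w_J^{(j)}(0)=0\quad\text{for } j\le23 .
\end{equation}
Let $\Lambda_J(\tau)=|G(\tau,w_J(\tau))|^2$. Then $\Lambda_J(0)=0$, and $\Lambda_J\to0$ uniformly on $[0,T]$ as $J\to\infty$. At $\tau=\tau_J$ the solution $w_J$ has $\mathsf a=J^{-3}$ and $n_l=j_l$. So $\Lambda_J(\tau_J)=0$, by \eqref{eq:solutions} and \eqref{eq:G}.

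Let $\Delta=\{|\xi|\le\eta r/2\}$. For $(t,\sigma,\xi)\in K$, let $f(t,\sigma,\xi)$ be the point with coordinates
\[
x_1=x_2=\xi,\qquad \tau=t\tau_J,\qquad w^{(j)}=w_J^{(j)}(t\tau_J),\qquad z=\sigma\Lambda_J(t\tau_J).
\]
We check, face by face, that $f(\partial K)\subset B(r)$.

\emph{The faces $\sigma=\pm1$.} Define $r_J>0$ by $\tau_J=cr_J^{2m}$. By \eqref{eq:tauJ} we have $r_J\ge r/2$ and $r^2-r_J^2\asymp J^{-3}$. Suppose that $\sigma=1$. Let $x_1$ follow, at constant speed, the curve given by Lemma~\ref{l:planar}(ii) for the data $r_J$, $t\tau_J$, $\xi$. Let $x_2$ follow the radial segment to $\xi$ at constant speed, so that $\alpha_2=0$. The clock then increases from $0$ to $t\tau_J$, with $\dot\tau=O(1)$. Set $y=w_J^{(23)}\circ\tau$. By \eqref{eq:structure} and \eqref{eq:wJ}, the horizontal lift satisfies $w^{(j)}=w_J^{(j)}\circ\tau$ for all $j$. So $P=0$ and $z=\Lambda_J\circ\tau$ along it, and it ends at $f(t,1,\xi)$. For large $J$, its energy is at most
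\begin{equation}\label{eq:energy}
r_J^2-\tfrac14r_J|\xi|+O(J^{-4})<r^2-\tfrac18r|\xi| .
\end{equation}
Hence $f(t,1,\xi)\in B(r)\cap C_1$. Exchanging the two planes, we get the same bound for $\sigma=-1$, and $f(t,-1,\xi)\in B(r)\cap C_2$.

\emph{The faces $t=0$ and $t=1$.} Here $\Lambda_J$ vanishes, so $f(t,\sigma,\xi)=f(t,\pm1,\xi)\in B(r)$. Moreover $f(0,\sigma,0)=o$, and $f(1,\sigma,0)$ is a point of $Z\cap U_J$ that does not depend on $\sigma$.

\emph{The face $|\xi|=\eta r/2$.} By \eqref{eq:energy}, the point $f(t,1,\xi)$ lies in the closed ball of radius $r\sqrt{1-\eta/16}$. This is a compact subset of the open set $B(r)$, and it does not depend on $J$. Since $|f(t,\sigma,\xi)-f(t,1,\xi)|\le2\sup_{[0,T]}\Lambda_J\to0$, we have $f(t,\sigma,\xi)\in B(r)$ for large $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The structure \eqref{eq:structure} is polynomial and bracket-generating, and it is complete because it is triangular. Fix $r>0$. By Lemmas~\ref{l:isolation} and~\ref{l:cycles}, for all large $J$ the sets $Z_J$ satisfy the hypotheses of Lemma~\ref{l:bridge}, with bridges contained in $B(r)$. These bridges are the required maps $\mathbb{S}^3\to B(r)$.
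\end{proof}

\section{The smooth example}\label{s:smooth}

\begin{proof}[Proof of Proposition~\ref{p:smooth}]
Let $\psi(\tau)=e^{-1/\tau^2}\sin(1/\tau)$, with $\psi(0)=0$. On $\C^2\times\R^3$, with coordinates $(x_1,x_2,y,\tau,z)$, consider the triangular structure
\[
d\tau=\alpha_1+\alpha_2,\qquad dz=\psi'(\tau)(\alpha_1-\alpha_2)+y^{2m}\,d(\mathrm{Re}\,x_1),
\]
with metric $|dx_1|^2+|dx_2|^2+dy^2$. Repeated brackets with $\partial_y$ produce $\partial_z$. Modulo $\partial_z$, the brackets of the two fields associated with $x_2$ produce $\partial_\tau$. So the structure is bracket-generating.

Let $\tau_*=1/(\pi j)$, which is a simple zero of $\psi$, and define $r_*>0$ by $\tau_*=cr_*^{2m}$. Take $\Delta=\{|\xi|\le\eta r_*\}$ and
\[
f(t,\sigma,\xi)=\big(\xi,\xi,0,t\tau_*,\sigma\psi(t\tau_*)\big).
\]
Follow the curve of Lemma~\ref{l:planar}(ii) in one plane and a radial segment in the other, keeping $y=0$. In this way we reach $f(t,\pm1,\xi)$ with energy at most $r_*^2-r_*|\xi|/4$. Since $\psi(0)=\psi(\tau_*)=0$, this also covers the faces $t=0$ and $t=1$. On the face $|\xi|=\eta r_*$, the distance from $f(t,1,\xi)$ to $f(t,\sigma,\xi)$ is at most $C(2\max_{[0,\tau_*]}|\psi|)^\beta$. This is $o(r_*)$ as $j\to\infty$, because $\psi$ is flat at $0$. We fix $j$ large enough that $f(\partial K)\subset\bar B(r_*)$. Then, for every $r>r_*$, the map $f$ is a bridge contained in $B(r)$, to a point where $\tau=\tau_*$.

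Let $T=cr^{2m}$, and define $\delta$ by $\tau_*=(1-\delta/2)T$, so that $\delta\downarrow0$ as $r\downarrow r_*$. Suppose that some $q\in Z$ has $\tau(q)=(1-\delta)T$, and let $\gamma^1,\gamma^2$ be the corresponding curves. By Lemma~\ref{l:routes}, along $\gamma^i$ we have $\int|\alpha_{3-i}|=O(\delta^{m/2})$ and
\[
\sup y^2\le\int\dot y^2\le r^2-\ell_i^2=O(\sqrt\delta),
\]
uniformly for $r$ near $r_*$. Integrating $dz$ along the two curves gives
\[
z(q)=\psi(\tau(q))+O(\delta^{m/2}),\qquad z(q)=-\psi(\tau(q))+O(\delta^{m/2}).
\]
Thus $\psi(\tau_*-\delta T/2)=O(\delta^{m/2})$. For small $\delta$ this contradicts $\psi'(\tau_*)\ne0$.

Therefore, for $r$ in a short interval $I_j$ with left endpoint $r_*$, the set $Z\cap\{\tau>(1-\delta)T\}$ is open and closed in $Z$. By Lemma~\ref{l:bridge}, the class of $f$ is non-zero in $H_3(\bar B(r))$, and hence in $H_3(B(r))$. Finally, $B(r)$ is open and closed in $\mathbb{S}^7\setminus S(r)$, where $\mathbb{S}^7=\R^7\cup\{\infty\}$. By Alexander duality, the complement of a topological $6$-sphere in $\mathbb{S}^7$ has trivial $H_3$. So $S(r)$ is not homeomorphic to $\mathbb{S}^6$.
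\end{proof}

\section{Applications}\label{s:applications}

\subsection{Spheres}

\begin{proof}[Proof of Corollary~\ref{c:spheres}]
The sphere $S(r)$ is a compact subset of $\mathbb{S}^{318}=\R^{318}\cup\{\infty\}$, and $B(r)$ is open and closed in its complement. By Alexander duality \cite[Ch.~6]{Spanier},
\[
\check H^{314}(S(r))\cong H_3(\mathbb{S}^{318}\setminus S(r)).
\]
The right hand side has $H_3(B(r))$ as a direct summand, so it has infinite rank by Theorem~\ref{t:main}. The last statement follows because \v{C}ech cohomology is homotopy invariant, and it is finitely generated for finite complexes and for compact topological manifolds.
\end{proof}

\subsection{Carnot groups}

\begin{proof}[Proof of Corollary~\ref{c:carnot}]
Give weight $1$ to the coordinates of $x_1,x_2$, weight $90$ to $\tau$, and weight $1+90(23-j)$ to $w^{(j)}$. Let $s_0$ be $90$ plus the weighted degree of $L$, and give weight $s_0$ to $z$. Every field of the orthonormal frame of \eqref{eq:structure} lowers the weighted degree of polynomials by at least one. So these fields generate a nilpotent Lie algebra of step at most $s_0$, and the flow of each of its elements is given by a finite exponential series.

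Send the first $17$ orthonormal generators of the Lie algebra of $\F=\F_{k,s}$ to these fields, and the remaining ones to zero. This integrates to a right action of $\F$ on $\R^{318}$, which is transitive by the bracket-generating condition. The map $\Pi(g)=o\cdot g$ is polynomial in exponential coordinates. It sends horizontal curves to horizontal curves without increasing their length. Moreover, any horizontal curve of $\R^{318}$ has a horizontal lift of the same length, through any prescribed point above either of its endpoints.

In particular, $\Pi$ maps the open unit ball of $\F$ onto $B(1)$, and the closed one onto $\bar B(1)$. If the unit ball of $\F$ were definable in an o-minimal structure, its image would be definable too. By the triangulation theorem \cite[Ch.~8]{vdD}, a definable set is homeomorphic to a union of open simplices of a finite complex, and so its homology is finitely generated. This contradicts Theorem~\ref{t:main}, and proves (i).

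For (ii), let $H=\Pi^{-1}(o)$ be the stabilizer of $o$. By the lifting property, $\dd(g,H)=\dd(o,\Pi(g))$. The map $\Pi$ is a principal $H$-bundle over $\R^{318}$, so it is trivial. Since $\F$ is contractible, so is $H$. The tube of radius $r$ around $H$ is $\Pi^{-1}(B(r))\simeq H\times B(r)$, and we conclude by Theorem~\ref{t:main}.
\end{proof}

\end{document}
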